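\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\si{\sigma}
\def\eps{\varepsilon}
\def\d{\,{\rm d}}
\def\fine{{\hfill\qedsymbol}}
\renewcommand{\S}{{\mathcal S}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[]{The range of the abscissae of uniform and absolute convergence in the Selberg classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} Kaczorowski and Perelli proved that $\si_u(F)=\si_a(F)$ in the Selberg class $\S$. They asked whether this extends to linear combinations and to the extended class $\S^\sharp$, and they expected the common value in $\S$ to be $1$. We show that the equality holds for linear combinations but fails in $\S^\sharp$ in every degree $d>2$, and for each $d>4$ we find all possible pairs $(\si_u,\si_a)$. We also show that the values of $\si_a$ on $\S\setminus\{1\}$ fill exactly the interval $(1/2,1]$.

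\vskip.5cm
\section{Introduction}

Given a somewhere convergent Dirichlet series
\[
F(s)=\sum_{n=1}^\infty \frac{a(n)}{n^s},
\]
we write $\si_b(F)$, $\si_u(F)$ and $\si_a(F)$ for its abscissae of {\it boundedness}, {\it uniform convergence} and {\it absolute convergence}. By classical theorems of Bohr,
\[
\si_b(F)=\si_u(F)\leq\si_a(F)\leq\si_u(F)+\tfrac12,
\]
and Bohnenblust-Hille \cite{BH} showed that the constant $1/2$ is optimal.

We study these abscissae in the presence of a functional equation. The {\it extended Selberg class} $\S^\sharp$ consists of the non-zero Dirichlet series, absolutely convergent for $\si>1$, such that $(s-1)^mF(s)$ is entire of finite order for some integer $m\geq0$ and
\[
\Phi(s)=Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j)F(s)\quad\text{satisfies}\quad \Phi(s)=\omega\overline{\Phi(1-\overline s)},
\]
with $Q,\lambda_j>0$, $\Re\mu_j\geq0$ and $|\omega|=1$. The {\it degree} is $d=2\sum\lambda_j$. The {\it Selberg class} $\S$ requires in addition the Ramanujan condition $a(n)\ll n^\eps$ and an Euler product: $\log F(s)$ is a Dirichlet series supported on prime powers, with coefficients $O(n^\vartheta)$ for some $\vartheta<1/2$. The only function of degree $0$ in $\S$ is $1$; see \cite{CG}.

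Kaczorowski-Perelli \cite[Theorem 1]{KP} proved that every $F\in\S$ satisfies
\begin{equation}\label{eq}
\si_b(F)=\si_u(F)=\si_a(F).
\end{equation}
In fact \eqref{eq} holds whenever $a(n)$ is multiplicative; see Bohr \cite{Bo} and Brevig-Heap \cite{BrH}. For $F\in\S^\sharp$ of degree $d>0$ the known restrictions are
\begin{equation}\label{known}
\frac12\leq\si_u(F)\leq\si_a(F)\leq1,\qquad \si_a(F)\geq\frac12+\frac1{2d}.
\end{equation}
The first inequality comes from the growth of $F(s)$ for $\si<1/2$. The last one is due to Kaczorowski-Perelli \cite{KP6}, \cite[Section 2]{KP}, and Raghunathan \cite{Ra} extended it to a wider class.

Three problems are left open in \cite{KP}: whether \eqref{eq} holds for linear combinations of functions of $\S$, whether it holds in $\S^\sharp$, and whether $\si_a(F)=1$ for all $F\in\S\setminus\{1\}$. We settle all three. The first has a positive answer, even with polynomial coefficients.

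\medskip
{\bf Theorem 1.} {\sl Let $F_1,\dots,F_N\in\S$ be distinct, let $P_1,\dots,P_N$ be non-zero Dirichlet polynomials and let $F=\sum_jP_jF_j$. Then}
\[
\si_b(F)=\si_u(F)=\si_a(F)=\max_j\si_a(F_j).
\]

\medskip
It follows that {\it \eqref{eq} holds for every $F\in\S^\sharp$ of degree $d<2$}. Indeed, by \cite{KP1} and \cite{KP7} such a function is a Dirichlet polynomial or, after a vertical shift, a combination of Dirichlet $L$-functions with Dirichlet polynomial coefficients. In every degree above $2$ the answer changes, and above $4$ there is no restriction other than \eqref{known}.

\medskip
{\bf Theorem 2.} {\sl Let $d>2$ be real and $1/2\leq\alpha\leq\beta\leq1$.

{\rm(i)} If $d>4$, there exists $F\in\S^\sharp$ of degree $d$ with
\[
\si_u(F)=\alpha,\qquad\si_a(F)=\beta
\]
if and only if $\beta\geq\frac12+\frac1{2d}$. In this case $F(s)$ can be chosen entire and with bounded coefficients.

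{\rm(ii)} If $2<d\leq4$, an entire $F\in\S^\sharp$ of degree $d$ with these abscissae exists whenever $\alpha\geq\frac12+\frac1{2d}$ and $\beta-\alpha<\frac12-\frac1d$.}

\medskip
In particular, a function satisfying all the axioms of $\S$ except the Euler product can have $\si_u(F)=1/2$ and $\si_a(F)=1$. This is the largest gap possible for any Dirichlet series.

We turn to the value of the common abscissa in $\S$. The lifts in \cite[Section 2]{KP} give functions in $\S^\sharp$ with $\si_a(F)$ near $1/2$, but they do not satisfy the Ramanujan condition. Small values occur inside $\S$ as well.

\medskip
{\bf Theorem 3.} {\sl Let $d>80/19$ be real, and let
\[
\frac12+\frac1{2d}<\beta\leq1,\qquad \beta<\frac{19}{80}(d-1);
\]
the last condition is automatic if $d>99/19$. Then there exists an entire $F\in\S$ of degree $d$ with $\si_b(F)=\si_u(F)=\si_a(F)=\beta$.}

\medskip
Thus $\frac12+\frac1{2d}$ is the infimum of $\si_a(F)$ over the functions of degree $d$ in $\S$, for every $d>80/19$. Letting $d$ vary, we get from \eqref{eq}, \eqref{known} and Theorems 2 and 3 the exact range of the abscissae in both classes.

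\medskip
{\bf Corollary.} {\sl The set of pairs $(\si_u(F),\si_a(F))$, for $F(s)$ of positive degree, is
\[
\begin{array}{ll}
\{(\beta,\beta):\ 1/2<\beta\leq1\}&\text{in }\S,\\[2pt]
\{(\alpha,\beta):\ 1/2\leq\alpha\leq\beta\leq1,\ \beta>1/2\}&\text{in }\S^\sharp.
\end{array}
\]}

{\bf Remark.} As noted in \cite{KP}, Selberg's orthonormality conjecture implies $\si_a(F)=1$. Hence Theorem 3 is incompatible with that conjecture for the axiomatic class $\S$. Since $d$ is real, it is also incompatible with the degree conjecture. Our functions come from a fixed point argument and have no evident arithmetic meaning. They measure the strength of the axioms and say nothing about automorphic $L$-functions. \fine

\medskip
Theorems 2 and 3 rest on the construction in Section 2, which corrects a given Dirichlet series so that it acquires a functional equation. Placing the correction on products of two integers of equal size gives Theorem 2(i), and placing it on the primes gives Theorem 3. There are precedents for this flexibility. Hecke \cite{He} found infinite-dimensional spaces of solutions in degree 2, and Kulikov-Nazarov-Sodin \cite{KNS} showed that all sufficiently dense pairs of discrete sets carry Fourier summation formulae. Our condition $d>2$ is analogous to their supercriticality. We also use Bohr's passage to several variables \cite{Bo} and the random-sign approach to the Bohnenblust-Hille theorem, for which see Boas \cite{Boas}.

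Our method leaves some cases in fixed degree undecided.

\medskip
{\bf Question.} Does \eqref{eq} hold in $\S^\sharp$ in degree $2$? Does Theorem 2(i) extend to $2<d\leq4$? Is the value $\frac12+\frac1{2d}$ attained in $\S$ for some $d>1$? \fine

\section{The correction operator}

Fix $d>2$ and $2/d<\kappa<\tau<1$, and for $j\in\ZZ$ put
\[
X_j=e^j,\qquad V_j=X_j^\kappa,\qquad T_j=X_j^\tau,\qquad \lambda=d\kappa-1>1.
\]
Implied constants may depend on the fixed parameters and auxiliary functions. Unless otherwise stated, they do not depend on $j$, on the number $Q$ below, or on the functions being estimated.

We work with real measures on $\RR$, and we identify a function $f$ with $f(u)\d u$. We write $z=x+it$ and
\[
\widehat\nu(z)=\int e^{-zu}\d\nu(u).
\]
A Dirichlet series $\sum c(n)n^{-s}$ is identified with $\nu=\sum c(n)n^{-1/2}\delta_{\log n}$, so its value at $s=1/2+z$ is $\widehat\nu(z)$. Let $H_x$ be the real Hilbert space with norm
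\[
\|f\|_x^2=\int f(u)^2e^{-2xu}\d u=\frac1{2\pi}\int|\widehat f(x+it)|^2\d t.
\]

If $\psi\in C_c^\infty(\RR)$ and $\widehat\nu$ converges absolutely on $\Re\zeta=c$, Fourier inversion shows that the transform of $\psi(u-j)\d\nu(u)$ is
\begin{equation}\label{cut}
\frac1{2\pi i}\int_{(c)}X_j^{\zeta-z}\,\widehat\psi(z-\zeta)\,\widehat\nu(\zeta)\d\zeta.
\end{equation}
Taking $c=0$ and $\psi=1$ on $[-2,2]$, we get for $\nu$ supported in $[j-2,j+2]$
\begin{equation}\label{shift}
\widehat\nu(x+it)\ll X_j^{-x}\int\frac{|\widehat\nu(iv)|}{(1+|t-v|)^3}\d v\qquad(|x|\leq1).
\end{equation}
We also need Gallagher's inequality \cite[Lemma 1]{Ga} in the form
\begin{equation}\label{gal}
\int_{-U}^U|\widehat\nu(it)|^2\d t\ll\frac UT\int\big(T\,|\nu|([u,u+1/T])\big)^2\d u\qquad(U\geq T>0).
\end{equation}
To see it, apply Plancherel's theorem to the convolution of $e^{-it_0u}\d\nu(u)$ with $T\mathbf 1_{[0,1/T]}$, and cover $[-U,U]$ by $O(U/T)$ intervals $|t-t_0|\leq T$.

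For $j\geq0$, we call a finite measure $\nu$ supported in $[j-2,j+2]$ a {\it $j$-block of size $M$} if
\begin{equation}\label{block}
\begin{split}
|\widehat\nu(z)|&\leq MX_j^{-d}\qquad\ \ (|x|\leq1,\ |t|\leq V_j),\\
\int_{-U}^U|\widehat\nu(it)|^2\d t&\leq M^2U/V_j\qquad(U\geq V_j).
\end{split}
\end{equation}
By \eqref{shift} and the Cauchy-Schwarz inequality, for $|x|\leq1$ and $U\geq V_j$ such a block satisfies
\begin{equation}\label{block2}
\int_{-U}^U|\widehat\nu(x+it)|^2\d t+\max_{|t|\leq U}|\widehat\nu(x+it)|^2\ll M^2X_j^{-2x}U/V_j.
\end{equation}

For $Q\geq1$ let
\[
\chi(z)=Q^{-2z}\frac{\Gamma(d-dz/2)}{\Gamma(d+dz/2)}.
\]
This function is holomorphic for $x<2$ and satisfies $\chi(z)\chi(-z)=1$. By Stirling's formula,
\begin{equation}\label{stir}
\chi(z)\ll Q^{-2x}(1+|t|)^{-dx}\qquad(|x|\leq1).
\end{equation}
For a series with real coefficients, the identity
\begin{equation}\label{fe}
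F(\tfrac12+z)=\chi(z)F(\tfrac12-z)
\end{equation}
is a functional equation of degree $d$, with $\Phi(s)=Q^s\Gamma(\frac d2s+\frac{3d}4)F(s)$.

Let $\nu$ be a finite measure of compact support. By \eqref{stir} and the Paley-Wiener theorem for strips, there is a real function $R\nu$, lying in $H_x$ for all $1/(2d)<x\leq1$, such that on these lines
\[
\widehat{R\nu}(z)=\chi(z)\widehat\nu(-z).
\]

\medskip
{\bf Lemma 1.} {\sl Let $1/(2d)<x\leq1$. If $\nu$ is a $j$-block of size $M$, and $h\in L^2$ is supported in $[k-1,k+1]$ with $k\in\ZZ$, then
\[
\|R\delta_0\|_x\ll Q^{-2x},\quad\ \|R\nu\|_x\ll Q^{-2x}MX_j^{-\lambda x},\quad\ \|Rh\|_x\ll Q^{-2x}X_k^x\|h\|_0.
\]
If $x>1/d$, the same bounds hold for the norm $\sup_ue^{-xu}|f(u)|$ in place of $\|f\|_x$, provided the second one is multiplied by $X_j^{\kappa/2}$.}

\medskip
{\it Proof.} The first and third bounds follow from \eqref{stir} and Plancherel's theorem. For the second, we estimate the $L^2$-norm of $\chi(z)\widehat\nu(-z)$ on $\Re z=x$. The range $|t|\leq V_j$ contributes $O(Q^{-2x}MX_j^{-d})$, and $d>\lambda x$. By \eqref{block2}, the range $U<|t|\leq2U$ with $U=V_j,2V_j,4V_j,\dots$ contributes
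\[
\ll Q^{-2x}U^{-dx}MX_j^x(U/V_j)^{1/2}.
\]
The sum over $U$ converges since $dx>1/2$, and $X_j^xV_j^{-dx}=X_j^{-\lambda x}$.

The supremum is at most the $L^1$-norm of the transform on the same line. For $\delta_0$ we bound this by \eqref{stir}, and for $h$ by the Cauchy-Schwarz inequality. For $\nu$, the Cauchy-Schwarz inequality multiplies each dyadic term by $O(U^{1/2})$, and the sum still converges if $dx>1$. \fine

\medskip
We now describe how to replace a function by a Dirichlet series. A {\it quadrature} is a family of finitely supported real measures $w_j=\sum_nw_j(n)\delta_{\log n}$, indexed by $j\geq j_0$ for some $j_0\geq3$, with the following two properties. First,
\begin{equation}\label{q1}
|w_j|([u,u+1/T_j])\ll1/T_j\qquad(u\in\RR).
\end{equation}
Second, for some fixed $r$ and all smooth $h$ supported in $[j-2,j+2]$,
\begin{equation}\label{q2}
\int h\d w_j-\int h(u)\d u\ll X_j^{-d-2}T_j^{-r}\max|h^{(r)}|.
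\end{equation}

Fix an integer $K\geq(d+1)/(\tau-\kappa)$ and a real $\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$ and $\int u^k\phi(u)\d u=0$ for $1\leq k<K$. For $j\geq0$ put $\phi_j(u)=T_j\phi(T_ju)$. Then
\begin{equation}\label{phi}
\widehat\phi_j(z)=\widehat\phi(z/T_j)=1+O(X_j^{-d-1})\qquad(|x|\leq1,\ |t|\leq V_j).
\end{equation}
Fix also a non-negative $\eta\in C_c^\infty(-1,1)$ with $\sum_j\eta(u-j)=1$. For a locally square integrable $f$ we write
\[
f_j(u)=\eta(u-j)f(u),\qquad D_jf=(f_j*\phi_j)\,w_j,\qquad E_jf=D_jf-f_j,
\]
with $D_jf=0$ for $j<j_0$. Then $Df=\sum_jD_jf$ is a Dirichlet series without constant term. Its $n$-th coefficient is
\begin{equation}\label{coef}
n^{1/2}\sum_{j\geq j_0,\ |j-\log n|\leq2}w_j(n)\,(f_j*\phi_j)(\log n).
\end{equation}

Finally, let $S=\sum_{n\geq2}c(n)n^{-s}$ have real coefficients. For $j\geq0$ let $S_j$ be its part with $X_j\leq n<X_{j+1}$, and put
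\[
B_j=S_j-S_j*\phi_j,\qquad S^\flat=\sum_{j\geq0}S_j*\phi_j,
\]
\[
m_j(S)^2=\sup_{U\geq T_j}\frac{T_j}U\int_{-U}^U|\widehat S_j(it)|^2\d t.
\]

\medskip
{\bf Lemma 2.} {\sl For $j\geq0$, the measures $B_j$ and $E_jf$ are $j$-blocks of size $O(m_j(S))$ and $O(\|f_j\|_0)$, respectively, and $\|S_j*\phi_j\|_0\ll m_j(S)$. For $j\geq j_0$ we have
\begin{equation}\label{samp}
\int(f_j*\phi_j)^2\d|w_j|\ll\|f_j\|_0^2,
\end{equation}
and $D_jf$ has total variation $O(\|f_j\|_0)$.}

\medskip
{\it Proof.} The supports are as required, since $T_j\geq1$. The bound for $\|S_j*\phi_j\|_0$ follows from Plancherel's theorem and the rapid decay of $\widehat\phi$. We have $\widehat B_j=(1-\widehat\phi_j)\widehat S_j$, so the second condition in \eqref{block} for $B_j$ follows from $V_j\leq T_j$. For $|x|\leq1$ and $|t|\leq V_j$, \eqref{shift} gives $\widehat S_j(z)\ll X_jm_j(S)$. The first condition then follows from \eqref{phi}.

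Next, we have
\[
(f_j*\phi_j)(u)^2\ll T_j\int_{|v-u|\leq1/T_j}f_j(v)^2\d v.
\]
Integrating against $|w_j|$ and using \eqref{q1} gives \eqref{samp}. By the Cauchy-Schwarz inequality and \eqref{q1} we deduce the bound for the total variation, and also
\[
\int\big(T_j|D_jf|([u,u+1/T_j])\big)^2\d u\ll\int(f_j*\phi_j)^2\d|w_j|\ll\|f_j\|_0^2.
\]
Hence \eqref{gal} for $D_jf$ and Plancherel's theorem for $f_j$ give the second condition in \eqref{block} for $E_jf$.

Let now $|x|\leq1$ and $|t|\leq V_j$. The function $h(u)=(f_j*\phi_j)(u)e^{-zu}$ satisfies $h^{(r)}\ll X_jT_j^{r+1/2}\|f_j\|_0$. Therefore \eqref{q2} and \eqref{phi} give
\[
\widehat{D_jf}(z)=\widehat f_j(z)\widehat\phi_j(z)+O(X_j^{-d}\|f_j\|_0)=\widehat f_j(z)+O(X_j^{-d}\|f_j\|_0),
\]
which is the first condition. For the finitely many $0\leq j<j_0$ the assertion on $E_jf=-f_j$ is trivial. \fine

\medskip
{\bf Proposition.} {\sl Fix a quadrature and $1/(2d)<\gamma\leq1/2$, and let $Q$ be sufficiently large. For every $S$ as above with
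\[
\|S\|_*^2=\sum_{j\geq0}X_j^{-2\gamma}m_j(S)^2<\infty
\]
there is a unique $f\in H_\gamma$ such that $g=f+S^\flat$ satisfies
\begin{equation}\label{fix}
g=R\delta_0+\sum_{j\geq0}RB_j+\sum_{j\in\ZZ}RE_jf.
\end{equation}
We have $\|f\|_\gamma\ll1+\|S\|_*$, and $\|f-\tilde f\|_\gamma\ll\|S-\tilde S\|_*$ if $\tilde f$ corresponds to $\tilde S$. If $S$ converges absolutely for $\si>1$, then
\[
F=1+S+Df
\]
is an entire function of degree $d$ in $\S^\sharp$.}

\medskip
{\it Proof.} Since $\|f_j\|_0\ll X_j^\gamma\|f\|_\gamma$, Lemmas 1 and 2 show that the linear operator $f\mapsto\sum_jRE_jf$ on $H_\gamma$ has norm
\[
\ll Q^{-2\gamma}\Big(\sum_{j\geq0}X_j^{(1-\lambda)\gamma}+\sum_{j<0}X_j^{2\gamma}\Big)\ll Q^{-2\gamma}.
\]
This is at most $1/2$ for large $Q$. The same lemmas give $\sum_j\|RB_j\|_\gamma\ll\|S\|_*$. They also give $\|S^\flat\|_\gamma\ll\|S\|_*$, since the supports of the $S_j*\phi_j$ have bounded overlap. The Neumann series now yields existence, uniqueness and the two bounds.

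In the rest of the proof constants may depend on $Q$ and $S$. The blocks $B_j$ and $E_jf$ have size $O(X_j^\gamma)$, so by Lemma 1 the series \eqref{fix} also converges in $H_1$. As $S^\flat$ vanishes for $u<-1$, we deduce that $\|f_j\|_0\ll X_j$ for $j<0$. Consider, for $|x|<1$,
\[
A(z)=1+\sum_{j\geq0}\widehat B_j(z)+\sum_{j\in\ZZ}\widehat{E_jf}(z).
\]
The terms with $j<0$ are $O(X_j^{1-x})$. By \eqref{block} and \eqref{block2}, those with $j\geq0$ are $O(X_j^{\gamma-d})$ if $V_j\geq|t|$ and $O(X_j^{1+\gamma}|t|^{1/2})$ otherwise. Thus $A(z)$ is holomorphic for $|x|<1$, with polynomial growth in closed substrips. Since \eqref{fix} converges in both $H_\gamma$ and $H_1$, we may transform it term by term and obtain
\begin{equation}\label{ghat}
\widehat g(z)=\chi(z)A(-z)\qquad(\gamma<x<1).
\end{equation}

By Lemma 2, $Df$ converges absolutely for $\si>1/2+\gamma$. For $1/2<x<1$ the transforms of $S$, $S^\flat$, $Df$ and $f$ all converge absolutely, and the definition of $A(z)$ reads $A(z)=F(1/2+z)-\widehat g(z)$. Hence
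\[
F(\tfrac12+z)=A(z)+\chi(z)A(-z).
\]
The right hand side is holomorphic for $|x|<1$, has polynomial growth in closed substrips, and satisfies \eqref{fe}. Since $\chi(z)$ has no poles for $x\leq0$, \eqref{fe} continues $F(s)$ to an entire function, which has finite order by Stirling's formula. Its first coefficient is $1$, so it is non-zero. \fine

\section{Proof of Theorem 1}

We start with a variant of an inequality of Bohr \cite{Bo}. For any Dirichlet series $F(s)$, any $\si>\si_u(F)$ and any $m\geq1$,
\begin{equation}\label{bohr}
\sum_{p\nmid m}|a(mp)|p^{-\si}<\infty.
\end{equation}
Indeed, the partial sums of $F(\si+it)$ are bounded by a constant $C$, uniformly in $t$. By Kronecker's theorem the bound persists when the numbers $p^{-it}$ are replaced by independent variables $z_p$ on the unit circle. In a partial sum of length $Y$, extract the coefficient of $\prod_{p^k\|m}z_p^k$ with respect to the variables $z_p$, $p\mid m$. Then extract the homogeneous part of degree one in the other variables. Both steps are averages of rotations with unimodular weights, so
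\[
\Big|\sum_{p\nmid m,\ mp\leq Y}a(mp)(mp)^{-\si}z_p\Big|\leq C.
\]
Choosing the $z_p$ to make all terms non-negative gives \eqref{bohr}.

Now let $F=\sum P_jF_j$, and denote the coefficients of $F_j$ and $P_jF_j$ by $a_j(n)$ and $b_j(n)$. Kaczorowski-Molteni-Perelli \cite{KMP} proved that distinct functions of $\S$ are linearly independent over the $p$-finite Dirichlet series, hence over the Dirichlet polynomials. So there are $m_1,\dots,m_N$ for which the matrix $(b_j(m_k))$ is invertible. For all large primes $p$, multiplicativity gives
\[
a(m_kp)=\sum_{j=1}^Nb_j(m_k)a_j(p)\qquad(k=1,\dots,N).
\]

Let $\si>\max(\si_u(F),1/2)$. Inverting this system and using \eqref{bohr}, we find that $\sum_p|a_j(p)|p^{-\si}<\infty$ for every $j$. The Ramanujan condition gives $\sum_p\sum_{k\geq2}|a_j(p^k)|p^{-k\si}<\infty$, and so $\si_a(F_j)\leq\si$ by multiplicativity. Therefore
\[
\max_j\si_a(F_j)\leq\max(\si_u(F),1/2).
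\]
If $N=1$ and $F_1=1$, all abscissae equal $-\infty$. Otherwise the left hand side exceeds $1/2$ by \eqref{known}, so it is at most $\si_u(F)$. The result follows, since $\si_u(F)\leq\si_a(F)\leq\max_j\si_a(F_j)$.

\section{Proof of Theorem 2}

The necessity in (i) is part of \eqref{known}, so we only have to construct $F(s)$. We choose $2/d<\kappa<\tau<1$ with
\[
\tau<\tfrac12\ \text{ in case (i)},\qquad \beta-\tfrac12+\tfrac\tau2\leq\alpha\ \text{ in case (ii)}.
\]
In this section constants may depend on $Q$, $S$ and $\eps$, and we write
\[
[\nu]=\sup_{t\in\RR}|\widehat\nu(it)|.
\]

We first choose $S$. Let $\mathcal N$ be the set of composite $n$ with no prime factor above $\exp\sqrt{\log n}$. There are $N^{1-o(1)}$ integers up to $N$ with no prime factor above $\exp\sqrt{(\log N)/2}$, see \cite{CEP}, and those exceeding $\sqrt N$ belong to $\mathcal N$ when $N$ is large. Hence, for any signs $\xi_n=\pm1$, the series
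\[
S=S'+S''=\sum_p\xi_pp^{\alpha-1-s}+\sum_{n\in\mathcal N}\xi_nn^{\beta-1-s}
\]
has $\si_a(S)=\beta$.

\medskip
{\bf Lemma 3.} {\sl The signs can be chosen so that for every $\eps>0$ and $j\geq0$}
\[
m_j(S)\ll X_j^{\beta-1+\tau/2+\eps},\qquad[S_j]\ll X_j^{\alpha-1/2+\eps}.
\]

\medskip
{\it Proof.} Choose the signs independently and uniformly. By Hoeffding's inequality, the event $|\sum\xi_nb_n|>y(\sum|b_n|^2)^{1/2}$ has probability at most $4e^{-y^2/4}$, for any complex $b_n$. The masses of $S_j$ have $\ell^2$-norm $O(X_j^{\beta-1})$ and $\ell^1$-norm $O(X_j^{\beta-1/2})$.

Put $y_j=\exp\sqrt{j+1}$. We apply the inequality with $y=C(j+1)y_j$ to two families of sums. The first consists of the $\widehat S_j(it)$ with $t\in X_j^{-1}\ZZ$ and $|t|\leq X_j$. The second is obtained from $\widehat{S_j''}(it)$ by replacing the numbers $p^{-it}$, $p\leq y_j$, by arbitrary $\lceil X_j\rceil$-th roots of unity. There are $\exp O((j+1)y_j)$ sums for each $j$. So for large $C$ there is a choice of signs for which, for all $j$, all these sums are $O((j+1)y_jX_j^{\beta-1})$.

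Passing to the nearest member of either family changes each $n^{-it}$ by $O((j+1)/X_j)$. Therefore
\[
\max_{|t|\leq X_j}|\widehat S_j(it)|+[S''_j]\ll X_j^{\beta-1+\eps}.
\]
For $U\geq X_j$ the mean value theorem for Dirichlet polynomials gives $\int_{-U}^U|\widehat S_j(it)|^2\d t\ll UX_j^{2\beta-2}$, and the bound for $m_j(S)$ follows. The bound for $[S_j]$ follows from $\beta-1\leq0\leq\alpha-1/2$ and the trivial estimate $[S'_j]\ll X_j^{\alpha-1/2}$. \fine

\medskip
By Lemma 3 and \eqref{shift}, the series $\sum_j\widehat S_j(z)$ converges uniformly and is bounded for $\alpha-1/2+\eps\leq x\leq1$. Thus $\si_b(S)\leq\alpha$.

Next we choose the quadrature. Let $Y_j=X_j^{1/2}$ in case (i) and $Y_j=1$ in case (ii), and put $Z_j=X_j/Y_j$. In both cases $Z_j/T_j$ is a fixed positive power of $X_j$. Let $w_j'$ be the uniform probability measure on the points $\log m$ with $Y_j<m\leq2Y_j$, and put
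\[
w_j''=\sum_{Z_j/20<k\leq20Z_j}\frac1k\,\delta_{\log k},\qquad w_j=w_j'*w_j''.
\]
Condition \eqref{q1} holds for $w_j''$, hence for $w_j$. Let $h$ be smooth and supported in $[j-2,j+2]$, and let $Y_j<m\leq2Y_j$. The function $h(\log my)/y$ is supported in $Z_j/20<y<20Z_j$, and its $r$-th derivative is $O(Z_j^{-r-1}\max|h^{(r)}|)$. The Euler-Maclaurin formula gives
\[
\sum_k\frac{h(\log mk)}k=\int h(u)\d u+O(Z_j^{-r}\max|h^{(r)}|).
\]
Averaging over $m$ proves \eqref{q2} for large $r$. We take $j_0$ with $Z_{j_0}>20$, so that $w_j(n)\neq0$ only for composite $n$.

Apply the Proposition with $\gamma=1/2$, which Lemma 3 allows, and let $F=1+S+Df$. The coefficients of $F(s)$ at the primes are $\pm p^{\alpha-1}$. Hence \eqref{bohr} with $m=1$ gives
\begin{equation}\label{low}
\si_u(F)\geq\alpha.
\end{equation}

We claim that for $j\geq0$
\begin{equation}\label{boot}
\|f_j\|_0\ll X_j^{b_0+\eps},\qquad\text{where}\quad b_0=\max\Big(\frac1{2d},\ \beta-1+\frac\tau2\Big).
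\end{equation}
Suppose that $\|f_j\|_0\ll X_j^b$ for some $b_0<b\leq1/2$; this is true for $b=1/2$. Then the blocks in \eqref{fix} have size $O(X_j^b)$, and Lemma 1 shows that $g\in H_x$ for $\max(1/(2d),b/\lambda)<x\leq1$. Since $f=g-S^\flat$, Lemmas 2 and 3 allow us to replace $b$ by any number greater than $\max(b_0,b/\lambda)$. As $\lambda>1$, iteration proves \eqref{boot}. By Lemma 2 it follows that
\begin{equation}\label{abs}
\si_a(Df)\leq\tfrac12+b_0.
\end{equation}

In case (ii) we have $1/2+b_0\leq\alpha$. Hence $\si_u(F)=\alpha$, by \eqref{low} and $\si_b(S)\leq\alpha$. If $\beta>\alpha$, then \eqref{abs} gives $\si_a(F)=\si_a(S)=\beta$. If $\beta=\alpha$, it gives $\alpha=\si_u(F)\leq\si_a(F)\leq\alpha$. This proves (ii).

From now on we are in case (i). If $\beta>\frac12+\frac1{2d}$, then $1/2+b_0<\beta$ and $\si_a(F)=\beta$ by \eqref{abs}. If $\beta=\frac12+\frac1{2d}$, the same conclusion follows from \eqref{abs} and \eqref{known}. The divisor bound gives $w_j(n)\ll X_j^{-1+\eps}$, and we have $f_j*\phi_j\ll T_j^{1/2}\|f_j\|_0$. Since $\tau/2$ and $b_0$ are both less than $1/4$, the coefficients \eqref{coef} are bounded, and so are those of $F(s)$.

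It remains to prove that $\si_b(Df)\leq\alpha$. Here we use the factorization of $w_j$. Both $\widehat{w_j'}$ and $\widehat{w_j''}$ are Dirichlet polynomials of length $O(X_j^{1/2})$ with coefficients $O(X_j^{-1/2})$, and $T_j\leq X_j^{1/2}$. By the Cauchy-Schwarz inequality and the mean value theorem,
\[
\int_I|\widehat w_j(it)|\d t\ll1
\]
for every interval $I$ of length $T_j$, uniformly in its position. Fourier inversion gives
\[
\widehat{D_jf}(it)=\frac1{2\pi}\int\widehat f_j(iv)\,\widehat\phi(iv/T_j)\,\widehat w_j(i(t-v))\d v.
\]
Splitting the integral into intervals of length $T_j$ and using the decay of $\widehat\phi$, we obtain
\begin{equation}\label{key}
[D_jf]\ll[f_j].
\end{equation}

We now iterate a second time. Suppose that $[f_j]\ll X_j^b$ for $j\geq0$, with $\alpha-1/2<b<1$. This is true for $b=3/4$, since $[f_j]\ll\|f_j\|_0$. By Lemma 3 and \eqref{key} we have $[B_j]+[E_jf]\ll X_j^b$. Let $b/\lambda<x<1$. For each block we use \eqref{block} when $|t|\leq V_j$, and \eqref{shift} with \eqref{stir} when $|t|>V_j$. This gives, uniformly in $t$,
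\[
\chi(z)A(-z)\ll1+\sum_{j\geq0}\big(X_j^{1/2-d}+X_j^{b-\lambda x}\big)+\sum_{j<0}X_j^{x+1/2}\ll1.
\]
Apply \eqref{cut} to $g$, with $\psi=\eta$ and $c=3/4$. By \eqref{ghat} and the polynomial growth of $A(z)$ we may move the line of integration to $\Re\zeta=x$, and we find that $[g_j]\ll X_j^x$.

Only $O(1)$ terms $S_k*\phi_k$ meet the support of $\eta(u-j)$. So \eqref{cut} with $c=0$ and Lemma 3 give $[g_j-f_j]\ll X_j^{\alpha-1/2+\eps}$. Hence $b$ may be replaced by any number greater than $\max(\alpha-1/2,b/\lambda)$. Iterating and using \eqref{key}, we arrive at
\[
[D_jf]\ll X_j^{\alpha-1/2+\eps}.
\]
As for $S$, this implies $\si_b(Df)\leq\alpha$. Together with \eqref{low} it gives $\si_u(F)=\alpha$, which completes the proof.

\section{Proof of Theorem 3}

Put $\gamma=\beta-1/2$. By hypothesis we can choose $2/d<\kappa<\tau<\tau'<19/40$ with $\beta<\kappa(d-1)/2$, that is, $\gamma+\kappa/2<\lambda/2$. We can then fix $x_1$ and $x_2$ with
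\begin{equation}\label{xx}
\max\Big(\frac1{2d},\frac\gamma\lambda\Big)<x_1<\gamma,\qquad\max\Big(\frac1d,\frac{\gamma+\kappa/2}\lambda\Big)<x_2<\frac12.
\end{equation}
Distribute the primes alternately into two sets $\mathcal P_0$ and $\mathcal P_1$. The coefficients on $\mathcal P_0$ will fix the abscissa, and those on $\mathcal P_1$ will produce the functional equation.

We first build a quadrature supported on $\mathcal P_1$. Baker-Harman-Pintz \cite[p.562]{BHP} proved that
\[
\pi(N+N^{21/40})-\pi(N)\gg N^{21/40}/\log N
\]
for all large $N$. Fix an integer $r\geq(d+2)/(\tau'-\tau)$. Divide $[j-2,j+2]$ into intervals $I$ of equal length $\ell\asymp X_j^{-\tau'}$, and divide each $I$ into $2r$ equal parts. Since $1-\tau'>21/40$, for large $j$ each part contains $\gg\ell X_j/j$ points $\log p$ with $p\in\mathcal P_1$.

Choose such points $u_1,\dots,u_r$, one in each odd-numbered part of $I$. They are $\gg\ell$ apart, so integrating the Lagrange interpolation formula gives
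\[
\int_Ih(u)\d u=\sum_{i=1}^rc_ih(u_i)+O(\ell^{r+1}\max|h^{(r)}|),
\]
with real $c_i\ll\ell$ independent of $h$. Average $\sum c_i\delta_{u_i}$ over all choices of the points, and sum over $I$. The resulting measures $w_j$ satisfy \eqref{q1}, \eqref{q2} and
\begin{equation}\label{wp}
w_j(p)\ll j/X_j.
\end{equation}

The factor $j$ in \eqref{wp} is the cost of using only primes, and we recover it with a weight. Let $\varrho(n)$ be the completely multiplicative function with $\varrho(p)=2+\log p$.

\medskip
{\bf Lemma 4.} {\sl For $N\geq2$ and $N^{1/2}\leq L\leq N$ we have}
\[
\sum_{N<n\leq N+L}\frac1{\varrho(n)}\ll\frac L{\log^2N}.
\]

\medskip
{\it Proof.} Write $n=mp$, where $p$ is the largest prime factor of $n$. By the Brun-Titchmarsh inequality, the terms with $m\leq N^{1/4}$ contribute
\[
\ll\frac L{\log^2N}\sum_m\frac1{m\varrho(m)}.
\]
The last sum converges because $\sum_p1/(p\log p)$ does.

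If $m>N^{1/4}$, then $n=n_1n_2$ with $n_1,n_2\geq N^{1/4}$. This is clear if $p\geq N^{1/4}$; otherwise $n$ has a divisor between $N^{1/4}$ and $N^{1/2}$. Since $\varrho(k)\geq\log k$ for all $k$, these $n$ have $\varrho(n)\gg\log^2N$, and the lemma follows. \fine

\medskip
Since $\tau<1/2$, Lemma 4 gives
\begin{equation}\label{cell}
\sum_{\log n\in I}\frac1{\varrho(n)}\ll\frac{X_j}{T_j(j+1)^2}
\end{equation}
for every $j\geq0$ and every interval $I$ of length $1/T_j$ meeting $[j,j+1]$. For $S=\sum_{n\geq2}c(n)n^{-s}$ put
\[
\tn S^2=\sum_nc(n)^2\varrho(n)n^{-2\gamma}.
\]
By \eqref{cell} and the Cauchy-Schwarz inequality,
\[
\big(T_j|S_j|(I)\big)^2\ll\frac{T_j}{(j+1)^2}\sum_{\log n\in I\cap[j,j+1)}c(n)^2\varrho(n).
\]
Inserting this in \eqref{gal} and summing over $j$, we obtain
\begin{equation}\label{mj}
\|S\|_*^2\leq\sum_{j\geq0}(j+1)^2X_j^{-2\gamma}m_j(S)^2\ll\tn S^2.
\end{equation}
So for large $Q$ the Proposition attaches a function $f$ to every $S$ with $\tn S<\infty$. We write $\mathcal C(S)=Df$; this series is supported on $\mathcal P_1$.

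\medskip
{\bf Lemma 5.} {\sl With implied constants independent of $Q$, we have
\[
\tn{\mathcal C(S)}\ll Q^{-2x_1}+\tn S,\qquad\tn{\mathcal C(S)-\mathcal C(\tilde S)}\ll\tn{S-\tilde S}.
\]
If $\tn S\leq1$ and $|c(n)|\leq M/\varrho(n)$ for all $n$, then the $p$-th coefficient of $\mathcal C(S)$ is $O((M+Q^{-2x_2})/\varrho(p))$.}

\medskip
{\it Proof.} From \eqref{coef}, \eqref{wp} and \eqref{samp} we get
\[
\tn{Df}^2\ll\sum_{j\geq j_0}j^2X_j^{-2\gamma}\|f_j\|_0^2.
\]
Since $f=g-S^\flat$, Lemma 2 gives
\[
\|f_j\|_0\ll X_j^{x_1}\|g\|_{x_1}+\sum_{|k-j|\leq3}m_k(S).
\]
As $x_1<\gamma$, these bounds and \eqref{mj} yield $\tn{Df}\ll\|g\|_{x_1}+\tn S$.

The blocks in \eqref{fix} have size $O(X_j^\gamma(1+\tn S))$, and the same bound holds for $\|f_j\|_0$ when $j<0$. Hence Lemma 1 and \eqref{xx} give $\|g\|_{x_1}\ll Q^{-2x_1}(1+\tn S)$, and the first estimate follows. The same argument applies to $f-\tilde f$. There the term $R\delta_0$ cancels and $1+\tn S$ is replaced by $\tn{S-\tilde S}$, which gives the second estimate.

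Under the last hypotheses, the pointwise part of Lemma 1 and \eqref{xx} give $g(u)\ll Q^{-2x_2}e^{x_2u}$, while \eqref{cell} gives $S_j*\phi_j\ll MX_j^{1/2}(j+1)^{-2}$. Since $x_2<1/2$, for $j\geq j_0$ we have
\[
\sup|f_j*\phi_j|\ll\sup|f_j|\ll(M+Q^{-2x_2})X_j^{1/2}j^{-2}.
\]
The assertion now follows from \eqref{coef} and \eqref{wp}. \fine

\medskip
We can now construct the Euler product. Let $\theta>0$ be small. Let $\mathcal B$ be the set of series $P=\sum_{p\in\mathcal P_1}a(p)p^{-s}$ with real coefficients such that
\[
\tn P\leq\theta,\qquad|a(p)|\leq\theta/\varrho(p).
\]
It is non-empty and complete in the metric given by $\tn\cdot$. For $P\in\mathcal B$ we define
\[
a(p)=\theta^2p^{\beta-1}/\varrho(p)\quad(p\in\mathcal P_0),\qquad F_P(s)=\prod_p\Big(1+\frac{a(p)}{p^s}\Big),
\]
and we put $S(P)=F_P-1-P$.

Let $e_k(P)$ be the part of $F_P$ supported on products of $k$ distinct primes. The series $e_1(P)-P$ does not depend on $P$, and its norm is $O(\theta^2)$ because $\sum_p1/(p\varrho(p))$ converges. So $\tn{e_1(P)}\leq2\theta$ for small $\theta$. The weight in $\tn\cdot$ is multiplicative, and the coefficients of $e_k(P)$ are the entries with $p_1<\dots<p_k$ of the $k$-th tensor power of $(a(p))$. Therefore
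\[
\tn{e_k(P)}\leq(2\theta)^k,\qquad\tn{e_k(P)-e_k(\tilde P)}\leq k(2\theta)^{k-1}\tn{P-\tilde P}.
\]
Summing over $k\geq2$, we obtain
\[
\tn{S(P)}\ll\theta^2,\qquad\tn{S(P)-S(\tilde P)}\ll\theta\,\tn{P-\tilde P}.
\]
Moreover, since $\beta\leq1$, the $n$-th coefficient of $S(P)$ is at most $\theta^2/\varrho(n)$ in absolute value.

Choose first $\theta$ small and then $Q$ large. By Lemma 5, the map $P\mapsto\mathcal C(S(P))$ is a contraction of $\mathcal B$ into itself. Its fixed point $P$ satisfies
\[
F_P=1+S(P)+\mathcal C(S(P)).
\]
The coefficients of $S(P)$ are bounded, so the Proposition shows that $F_P$ is an entire function of degree $d$ in $\S^\sharp$. Since $|a(p)|\leq1$, both $F_P$ and $\log F_P$ have coefficients bounded by $1$, and those of $\log F_P$ are supported on prime powers. Hence $F_P\in\S$.

Finally, the Cauchy-Schwarz inequality gives
\[
\sum_p\frac{|a(p)|}{p^\beta}\leq\tn{e_1(P)}\Big(\sum_p\frac1{p\varrho(p)}\Big)^{1/2}<\infty,
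\]
so $\si_a(F_P)\leq\beta$. On the other hand, $\sum_{p\in\mathcal P_0}a(p)p^{-\si}$ diverges for $\si<\beta$. Thus $\si_a(F_P)=\beta$, and Theorem 3 follows from \eqref{eq}.

\end{document}
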